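\documentclass[twoside,12pt]{amsart}
\usepackage{fullpage,amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\nl}{\mathcal{N}}
\newcommand{\Sch}{\mathcal{S}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\labelenumi}{(\roman{enumi})}

\begin{document}

\title[Non-rigidity of asymmetric unimodal maps]
{Non-rigidity of infinitely renormalizable unimodal maps
with an asymmetric critical point}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $\ell>1$ we construct infinitely renormalizable unimodal maps with the same stationary combinatorial type and the same power-law singularity, of order $\ell$ on both sides, which are not smoothly conjugate along their critical orbits. Inside one combinatorial class the renormalization operator can have a horseshoe, and the Hausdorff dimension of the critical Cantor set can vary. For $\ell=2$ there are examples which are $C^{1,1}$ and consist of two analytic pieces.
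\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Universality, as discovered by Feigenbaum and by Coullet and Tresser, says that the fine geometry of an infinitely renormalizable unimodal map depends only on its combinatorics and on the form of its singularity. For a quadratic critical point and bounded combinatorics this is a theorem. It is due to Sullivan \cite{S}, McMullen \cite{Mc} and Lyubich \cite{L} for analytic maps, and to de Melo and Pinto \cite{MP} for $C^2$ maps. Here we show that the principle is false for unimodal maps in general. It already fails when the two one-sided second derivatives at the critical point are different, even if their ratio is prescribed.

Fix $\ell>1$ and $0<\eps\le1$. Let $I=[-\eps,1]$, and let
$$
p(x)=x^\ell\quad(x\ge0),\qquad p(x)=|x/\eps|^\ell\quad(x\le0).
$$
We consider the maps $f=\phi\circ p$, where $\phi$ is an increasing $C^2$ diffeomorphism. The critical point $0$ has {\it order} $\ell$ and {\it asymmetry} $\eps$. Both numbers are invariant under increasing smooth changes of coordinates, and we only compare maps with the same $\ell$ and the same $\eps$. These maps are $C^r$ for $r<\ell$ if $\phi$ is smooth. The setting of \cite{MP} is $\ell=2$, $\eps=1$.

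The map $f$ is {\it normalized} if $f(I)\subset I$ and $f(1)=1$. Then
\begin{equation}\label{normal}
f(x)=f_{\eta,v}(x)=-\eps v+(1+\eps v)\,\Phi(p(x)),\qquad 0\le v\le1,
\end{equation}
where $\Phi$ is an increasing diffeomorphism of $[0,1]$, determined by its nonlinearity $\eta=\Phi''/\Phi'\in C^0[0,1]$. We give normalized maps the $C^2$ topology of $\phi$. Let $c_k(f)=f^k(0)$, and let $\CC(f)$ be the closure of this orbit. Two maps have the same {\it combinatorial type} if $c_k(f)\mapsto c_k(g)$ preserves order.

Let $\lambda<1$ be the smallest positive fixed point of $f^q$. We say that $f$ is {\it renormalizable with period $q$} if the intervals $f^k(\lambda I)$, $0\le k<q$, are disjoint and $Rf(x)=\lambda^{-1}f^q(\lambda x)$ is again normalized. Since $\lambda>0$, the operator $R$ keeps $\ell$ and $\eps$ fixed. An infinitely renormalizable map has {\it stationary type} if all the maps $R^if$ have the same combinatorial type. Its {\it scaling ratios} are $\rho_i(f)=c_{q^{i+1}}(f)/c_{q^i}(f)$.

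Finally, $f$ and $g$ are {\it differentiably conjugate at the critical point} if the map $c_k(f)\mapsto c_k(g)$ has a finite non-zero derivative at $0$. This is much weaker than the $C^{1+\alpha}$ conjugacy obtained in \cite{MP}.

\begin{theorem}\label{chaos}
Let $\ell>1$. For every sufficiently small $\eps>0$ there is a stationary combinatorial type with the following properties.
\begin{enumerate}
\item There are continuum many maps of this type, all of the form $\alpha+\beta e^{t p(x)}$, no two of which are differentiably conjugate at the critical point.
\item The operator $R$ has a compact invariant set of maps of this type on which it is semiconjugate to the full shift on two symbols. There is a periodic point of $R$ over every periodic sequence. In particular, $R$ has two fixed points of this type with different scaling ratios.
\end{enumerate}
\end{theorem}

The second theorem shows that the failure also occurs on open sets, and that it affects the Hausdorff dimension.

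\begin{theorem}\label{open}
Let $\ell>1$. For every sufficiently small $\eps>0$ there are a stationary combinatorial type and non-empty open sets $\UU_0,\UU_1\subset C^0[0,1]$ with the following properties.
\begin{enumerate}
\item For every $\eta\in\{0\}\cup\UU_0\cup\UU_1$ there is $v$ such that $f_{\eta,v}$ has this type.
\item Let $f$ and $g$ have this type, with nonlinearities in $\{0\}\cup\UU_0$ and in $\UU_1$, respectively. Then $\inf_i\|R^if-R^ig\|_{C^0}>0$, the maps $f$ and $g$ are not differentiably conjugate at the critical point, and neither of the sequences $\rho_i(f)$, $\rho_i(g)$ converges.
\item There is a fixed point $f_*$ of $R$, of the same type, such that $\dim_H\CC(f_*)$ is strictly larger than $\dim_H\CC(f)$ and $\dim_H\CC(g)$ for all such $f$ and $g$.
\end{enumerate}
\end{theorem}

For $\ell=2$ and $\eta=0$ the graph of $f$ consists of two parabolas. Thus universality fails even in the simplest family with a jump of the second derivative.

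Asymmetric critical points were introduced in renormalization theory by Arneodo, Coullet and Tresser \cite{ACT}, who studied period doubling. That renormalization exchanges the two sides of the critical point, so the expected attractor is an orbit of period two, depending on $\ell$ and $\eps$. Mestel and Osbaldestin \cite{MO} proved that such orbits exist. Our renormalizations do not exchange the two sides, and the oscillation in Theorem \ref{open} has a different cause. For symmetric critical points, see \cite{FMP,AL} for convergence of renormalization when the order is even, Gorbovickis and Yampolsky \cite{GY} when it is close to an even integer, and Martens \cite{Ma} for the existence of periodic points of $R$ for every order.

The closest negative results that we know are the following. Chandramouli, Martens, de Melo and Tresser \cite{CMMT} proved that period doubling renormalization is chaotic on $C^{1+\rm Lip}$ maps. Their maps are irregular at all scales, whereas those in Theorem \ref{chaos}(i) are analytic functions of $p$. Kozlovski and van Strien \cite{KS} found non-universal scaling when the two one-sided orders are different; there the scaling ratios degenerate, whereas ours stay away from $0$ and $1$. Martens and Winckler \cite{MW} discovered that renormalization can be unstable inside a topological class of Lorenz maps. As far as we know, ours are the first unimodal examples with a fixed power-law singularity of one order.

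The main lemma reduces $R$ to a map of one real variable. Put
\begin{equation}\label{scales}
T=\log(1/\eps),\qquad n=\lceil \tfrac23\log_\ell T\rceil,\qquad
D=\ell^{\,n},\qquad \delta=e^{-T/D}.
\end{equation}
To every real $K$ with $|K|\le D$ we attach, in Section \ref{types}, integers $j\sim 3D$ and $N\sim(\ell-1)D$ and an itinerary for the first return to $\lambda I$. Let
$$
P(\eta)=j\log\Phi'(1)+\frac{N}{\ell-1}\log\Phi'(0).
$$

\begin{lemma}\label{main}
There are constants $C(\ell)$ and $L(\ell)$ with the following property, for all small $\eps$ and all $|K|\le D$. Let $0\le\eta\le10$, $v\in[1-\delta,1]$, $t\in(0,9]$ and $\tilde v\in[0,1]$. There are $V\in[1-\delta,1]$, $E\in\mathbb{R}$ and $\tilde\eta\in C^0[0,1]$, depending continuously on $(\eta,v,t,\tilde v)$, such that:
\begin{enumerate}
\item if $v=V$ and $E=0$, then $f_{\eta,v}$ is renormalizable with the itinerary attached to $K$, with $\lambda=\eps(e^t-1)$, and $Rf_{\eta,v}=f_{\tilde\eta,\tilde v}$;
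\item $\left|E-\big(K-P(\eta)-(\ell-1)\log(e^t-1)\big)\right|\le C$;
\item $\|\tilde\eta-t\|_{C^0}\le Ct/D$;
\item if $\eta$ is $L$-Lipschitz, then so is $\tilde\eta$.
\end{enumerate}
\end{lemma}

Let us describe how the theorems follow. By (iii), a renormalized map has almost constant nonlinearity $t$. For such a map $P\approx D\,s(t)$, where $s$ is an explicit concave function with an interior maximum. By (ii), the successive values of $t$ satisfy
$$
(\ell-1)\log(e^{t_{i+1}}-1)\approx K-D\,s(t_i).
$$
This recursion is very steep wherever $s$ crosses the level $K/D$. For $K=D$ there are two crossings, and they give the horseshoe. For a bounded negative $K$, the value of $t_i$ alternates between order one and order $e^{-cD}$, which gives Theorem \ref{open}.

The idea behind Lemma \ref{main} is a cancellation. The length $\lambda$ is about $|(f^{q-1})'(c_1)|^{-1/(\ell-1)}$. If the critical orbit spends a long time near repelling periodic orbits, then $\lambda$ is very small, and it is very sensitive to their multipliers. The nonlinearity of $Rf$ is governed by the ratio $\lambda/|c_1|$. For a symmetric map with such an orbit this ratio is small too, and the sensitivity does no harm. Here $|c_1|\approx\eps$, so the ratio can be of order one. Long combinatorics near the full map go back to Eckmann, Epstein and Wittwer \cite{EEW}. The use of a topological fixed point theorem to find orbits of $R$ follows Epstein \cite{E} and Martens \cite{Ma}.

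\section{Renormalizing asymmetric maps}

From now on $\ell$ is fixed and $\eps$ is small. The constants in $O(\cdot)$ and $\asymp$, and the positive constants $c$, depend only on $\ell$. The symbol $o(1)$ refers to $\eps\to0$, uniformly in the other data. By \eqref{scales}, $D\asymp T^{2/3}$ and $\log(1/\delta)\asymp T^{1/3}$. Hence $\delta$ is smaller than any fixed power of $1/T$, and larger than any fixed positive power of $\eps$ or of $e^{-D}$.

\subsection{Nonlinearity}

We write $\nl F=F''/F'$ and $\Sch F=(\nl F)'-\frac12(\nl F)^2$. The latter is defined almost everywhere when $\nl F$ is Lipschitz. Recall the chain rules
$$
\nl(F\circ G)=(\nl F\circ G)\,G'+\nl G,\qquad
\Sch(F\circ G)=(\Sch F\circ G)\,(G')^2+\Sch G.
$$
We always assume $0\le\eta\le10$. Then $\Phi'\asymp1$ and $\Phi$ is convex. So $\Phi'(1)\ge1$, $\Phi(u)\le u$, and
\begin{equation}\label{convex}
f(x)\le(1+\eps v)x^\ell-\eps v\le x^\ell\qquad(0\le x\le1).
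\end{equation}

The diffeomorphism with constant nonlinearity $t$ is $\Phi_t(u)=(e^{tu}-1)/(e^t-1)$. Let
$$
s(t)=3\log\Phi_t'(1)+\log\Phi_t'(0)=3t-4\log\frac{e^t-1}{t}.
$$
Since $(e^t-1)/t=\int_0^1e^{tu}\,du$ is log-convex, $s$ is concave, and $s(0)=0$. To two decimal places,
\begin{equation}\label{table}
\begin{array}{c|cccccc}
t&1&2&6&7&8&9\\ \hline
s(t)&0.83&1.35&1.18&0.79&0.32&-0.21
\end{array}
\end{equation}
The function $\log(\Phi'/\Phi_t')$ vanishes somewhere in $[0,1]$ and has derivative $\eta-t$. Therefore
\begin{equation}\label{compare}
\|\log\Phi'-\log\Phi_t'\|_{C^0}\le\|\eta-t\|_{C^0}.
\end{equation}
This also holds for $t=0$, with $\Phi_0=\mathrm{id}$.

\subsection{The combinatorial types}\label{types}

Given $|K|\le D$, let $N$ be the largest odd integer such that
$$
N(T/D+\log D)\le(\ell-1)T-\log T-K-3D\log\ell.
$$
Let $j$ be the integer determined by
\begin{equation}\label{tuning}
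0\le(\ell-1)T-\log T-K-N(T/D+\log D)-j\log\ell<\log\ell .
\end{equation}
Since $\log D=o(T/D)$ and $T/D=o(D)$, we have $N=(\ell-1)D(1+o(1))$ and $j=3D(1+o(1))$. By \eqref{compare}, for $0\le t\le9$,
\begin{equation}\label{Ps}
|P(\eta)/D-s(t)|\le4\|\eta-t\|_{C^0}+o(1).
\end{equation}

Put $n_0=\lfloor\log_\ell T\rfloor$, $m=n_0+j$ and $q=1+m+Nn$. The {\it itinerary attached to $K$} is the word of signs
$$
\sigma_1\cdots\sigma_{q-1}=(-\,+^{m-1})\,(-\,+^{n-1})^N,
$$
where exponents denote repetition. It has an even number of minus signs. A map is renormalizable with this itinerary if it is renormalizable with period $q$ and $f^k$ has sign $\sigma_k$ on $\lambda I$ for $0<k<q$.

Extend the word to an infinite sequence by $\sigma_{iq+k}=\sigma_k$ for $0<k<q$, and $\sigma_{iq}=\sigma_i$. We say that $f$ {\it has type $\sigma$} if $c_k(f)$ has sign $\sigma_k$ for all $k\ge1$. This is the case if all the maps $R^if$ are renormalizable with the above itinerary.

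The word $-\,+^{n+1}$ occurs in $\sigma$ exactly at the positions congruent to $1$ modulo $q$. So an eventual period $Q$ of $\sigma$ would be a multiple of $q$, and then $Q/q$ would be another one. Hence $\sigma$ is not eventually periodic. Distinct points of the critical orbit thus have distinct itineraries, and these determine their order. So all maps of type $\sigma$ have the same combinatorial type.

\section{Pulling back along the critical orbit}

In this section $f=f_{\eta,v}$, with $0\le\eta\le10$ and $1-\delta\le v\le1$. Let $\gamma:[-\eps v,1]\to[0,1]$ be the inverse of $f|[0,1]$. On $Y=[-e^9,\frac12]$ define the decreasing maps
$$
H_k(y)=\gamma^k(-\eps y).
$$
Since $f(-\eps x)=f(x)$ for $0\le x\le1$, for $k\ge1$ the point $-\eps H_k(y)$ is the preimage of $-\eps y$ under $f^k$ with itinerary $-\,+^{k-1}$.

\subsection{One excursion}

\begin{lemma}\label{one}
Let $b=1/\Phi'(0)$. On $Y$ we have $H_k\ge c\,\eps^{1/\ell}$ for all $k\ge1$, and:
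\begin{enumerate}
\item $H_k\asymp e^{-T/\ell^k}$ and $|H_k'|=O(\ell^{-k}H_k)$ for $1\le k\le m$; also $|H_k'|\asymp\ell^{-k}H_k$ for $1\le k\le n$;
\item $\displaystyle -H_n'(y)=\frac{\delta\, b^{1/(\ell-1)}}{D(1-y)}\,(1+O(1/D))$ and $\displaystyle\nl H_n(y)=\frac{1+O(1/D)}{1-y}$;
\item $1-\delta\le H_m\le1$, $\ -H_m'\asymp T^{-1}(\ell\,\Phi'(1))^{-j}$ and $\nl H_m=O(1)$;
\item if $\eta$ is $L$-Lipschitz, for any $L\ge0$, then $\Sch H_n=O(1+L\delta^2)$ and $\Sch H_m=O(1+L)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $a=\eps v$ and $w=x+a$. Then $\gamma(x)=\psi(w)^{1/\ell}$, where $\psi(w)=\Phi^{-1}(w/(1+a))$. The map $\psi$ fixes $0$ and has bounded nonlinearity. So $\psi(w)=bw\,e^{O(w+\eps)}$ and $\psi'/\psi=e^{O(w)}/w$. By the chain rules,
\begin{equation}\label{step}
\gamma'(x)=\frac{\gamma(x)}{\ell w}\,e^{O(w)},\qquad
\nl\gamma(x)=-\frac{1-1/\ell}{w}+O(1),\qquad
\Sch\gamma(x)=O(w^{-2}+L).
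\end{equation}

Fix $y\in Y$. Put $x_k=\gamma^k(-\eps y)$, $w_k=x_k+a$ and $d_k=|H_k'(y)|$. Then $w_0=\eps(v-y)\asymp\eps$ and $x_1\asymp\eps^{1/\ell}$. By \eqref{convex}, $x_{k+1}\ge x_k^{1/\ell}\ge x_k$ for $k\ge1$. This proves the first assertion. It also gives $w_k=x_k(1+O(\eps'))$ for $k\ge1$, where $\eps'=\eps^{1-1/\ell}$. Hence
\begin{equation}\label{rec}
\log w_{k+1}=\frac{\log w_k+\log b}{\ell}+O(w_k+\eps').
\end{equation}
The error terms are bounded, so $w_k\asymp e^{-T/\ell^k}$ for all $k\ge0$. In particular,
$$
w_k=O(\delta)\ \text{ for } k\le n,\qquad \sum_{k\le n_0}w_k=O(1),\qquad x_{n_0}\ge c .
$$
Multiplying the first estimate in \eqref{step} along the orbit, we obtain
\begin{equation}\label{der}
d_k=\frac{\ell^{-k}w_k}{v-y}\,\exp O\Big(k\eps'+\sum_{i<k}w_i\Big).
\end{equation}
Thus $d_k\asymp\ell^{-k}w_k$ for $k\le n_0$, and $d_{n_0}\asymp1/T$.

For $k\ge n_0$ the inequality $x_{k+1}\ge x_k^{1/\ell}$ gives $1-x_k=O(\ell^{\,n_0-k})$. Also $\nl\gamma=O(1)$ on $[x_{n_0},1]$. So $\gamma'(x_k)=\Lambda^{-1}\exp O(\ell^{\,n_0-k})$, where $\Lambda=f'(1)=\ell(1+a)\Phi'(1)\ge\ell$. Therefore
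$$
d_k\asymp T^{-1}\Lambda^{n_0-k}=O(\ell^{-k}w_k)\qquad(k\ge n_0).
$$
This proves (i). It also proves the first two assertions of (iii), because $\ell^{-j}=o(\delta)$ and $(1+a)^j\asymp1$.

Next, sum \eqref{rec} up to $k=n$. We get
$$
\log w_n=\frac{\log w_0}{D}+\frac{1-1/D}{\ell-1}\log b+O(\delta)
=-\frac TD+\frac{\log b}{\ell-1}+O(1/D).
$$
Since $n\delta=O(1/D)$ and $v-y=(1-y)(1+O(\delta))$, formula \eqref{der} gives the first estimate in (ii).

Finally, the chain rules give
$$
\nl H_k(y)=-\sum_{i<k}\nl\gamma(x_i)\,d_i,\qquad
\Sch H_k(y)=\sum_{i<k}\Sch\gamma(x_i)\,d_i^2 .
$$
By \eqref{step}, the terms of these sums are $O(\ell^{-i})$ and $O(\ell^{-2i}(1+Lw_i^2))$, respectively. This proves (iv) and the rest of (iii). For $k=n$, by \eqref{step} and \eqref{der}, the first sum is
$$
\frac{1+O(n\delta)}{v-y}\sum_{i<n}(1-1/\ell)\,\ell^{-i}=\frac{1+O(1/D)}{1-y}.
$$
This completes (ii).
\end{proof}

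\subsection{The return branch}

We have $H_n\asymp\delta$, so $H_n(Y)\subset Y$, and we can define
$$
\Psi=H_m\circ H_n^{N}:Y\to[1-\delta,1].
$$
The map $\Psi$ is increasing, and $-\eps\Psi(y)$ is the preimage of $-\eps y$ under $f^{q-1}$ with itinerary $\sigma_1\cdots\sigma_{q-1}$.

\begin{lemma}\label{return}
On $Y$ we have
$$
\log\Psi'=K-(\ell-1)T-P(\eta)+O(1),\qquad
\nl\Psi(y)=\frac{1+O(1/D)}{1-y}.
$$
If $\eta$ is $L$-Lipschitz, then $\nl\Psi$ has Lipschitz constant $O(1+L\delta^2)$.
\end{lemma}

\begin{proof}
In the composition $\Psi$, every factor $H_n$ except the first is evaluated at a point of size $O(\delta)$. Since $N=O(D)$, the product of the $N$ errors in Lemma \ref{one}(ii) is bounded above and below. Hence
$$
\Psi'\asymp T^{-1}(\ell\,\Phi'(1))^{-j}\,(\delta/D)^N\,\Phi'(0)^{-N/(\ell-1)},
$$
and the first formula follows from \eqref{tuning}.

Write $\Psi=G\circ H_n$. As $|H_n'|=O(\delta)$, the chain rules give $\nl G=O(1)$ and $\Sch G=O(1+L)$. Therefore $\nl\Psi=\nl H_n+O(\delta)$ and $\Sch\Psi=O(1+L\delta^2)$. The remaining assertions follow.
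\end{proof}

Let $0<\nu\le e^9$ and $\lambda=\eps\nu$. If $x\in I$, then $\lambda x=-\eps y$ with $y=-\nu x\in Y$. So we can define diffeomorphisms $B_k$ of $I$ onto subintervals of $I$ by
$$
B_{q-1}(x)=-\eps\Psi(-\nu x),\qquad B_{k-1}=f\circ B_k\quad(0<k<q).
$$
Then $B_0(x)=\lambda x$, and $B_{q-k}$ has sign $\sigma_k$ for $0<k<q$.

\begin{lemma}\label{branches}
The intervals $B_k(I)$, $0\le k<q$, are disjoint, and $|B_k'|=O(\delta\nu)$. If $\nu\ge1$, then $|B_{n-1}'|$ and $|B_{2n-1}'|$ are at least $\delta^{\ell+2}$.
\end{lemma}

\begin{proof}
For $k>0$, a point of $B_k(I)$ has one of the forms $H_i(y)$, $-\eps H_n(y)$, $-\eps H_m(y)$, with $y\in Y$ and $i\ge1$. We have $H_i\ge c\,\eps^{1/\ell}>\lambda$, so this point is not in $\lambda I$. Thus the points of $B_k(I)$ first enter $\lambda I$ at time $k$, and the intervals are disjoint.

We have $B_0'=\eps\nu$, and $B_k(x)=H_k(-\nu x)$ for $0<k<n$. For $k\ge n$, the map $B_k$ is $H_n(-\nu x)$, followed by an iterate of $H_n$, and then by one of the maps $H_i$ with $0\le i<m$ or by $-\eps H_m$. The upper bound now follows from Lemma \ref{one}(i). Since $B_{2n-1}(x)=H_{n-1}(H_n(-\nu x))$, the same lemma gives
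$$
|B_{n-1}'|\asymp\nu\,\delta^\ell/D,\qquad |B_{2n-1}'|\asymp\nu\,\delta^{\ell+1}/D^2 ,
$$
and the lower bound follows.
\end{proof}

\section{Proofs of the main results}

\subsection{Proof of Lemma \ref{main}}

Let $\nu=e^t-1$ and $\lambda=\eps\nu$. For $z,u\in[0,1]$ put
$$
y(z)=\lambda\tilde v-(\lambda\tilde v+\nu)z,\qquad
\Theta(z)=\frac{\Psi(\lambda\tilde v)-\Psi(y(z))}{\Psi(\lambda\tilde v)-\Psi(-\nu)},\qquad
\hat\Phi(u)=\frac{\Phi(\lambda^\ell u)}{\Phi(\lambda^\ell)}.
$$
Both $\Theta$ and $\hat\Phi$ are increasing diffeomorphisms of $[0,1]$. Define
\begin{equation}\label{defs}
V=\Psi(\lambda\tilde v),\qquad
E=\log\frac{\eps\,(\Psi(\lambda\tilde v)-\Psi(-\nu))}{(1+\eps v)\,\Phi(\lambda^\ell)},\qquad
\tilde\eta=\nl(\Theta^{-1}\circ\hat\Phi).
\end{equation}
These depend continuously on the data.

(i) Suppose that $v=V$ and $E=0$. Let $x\in I$ and $z=\Theta^{-1}(\hat\Phi(p(x)))$. Since $p(\lambda x)=\lambda^\ell p(x)$, formula \eqref{normal} gives
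$$
-f(\lambda x)/\eps=\Psi(\lambda\tilde v)-\hat\Phi(p(x))\,(\Psi(\lambda\tilde v)-\Psi(-\nu))=\Psi(y(z)).
$$
Moreover $-y(z)/\nu=-\eps\tilde v+(1+\eps\tilde v)z=f_{\tilde\eta,\tilde v}(x)$. Therefore
\begin{equation}\label{conj}
f(\lambda x)=B_{q-1}(f_{\tilde\eta,\tilde v}(x)),\qquad
f^q(\lambda x)=\lambda f_{\tilde\eta,\tilde v}(x).
\end{equation}
By Lemma \ref{branches}, the intervals $f^k(\lambda I)$, $0\le k<q$, are disjoint, and they follow the required itinerary. By (iii), proved below, $0\le\tilde\eta\le10$. Then \eqref{convex} shows that $\lambda$ is the smallest positive fixed point of $f^q$.

(ii) We have $\lambda\tilde v+\nu\asymp\nu$ and $\Phi(\lambda^\ell)\asymp\eps^\ell\nu^\ell$. By Lemma \ref{return} and the Mean Value Theorem,
$$
E=K-P(\eta)-(\ell-1)\log\nu+O(1).
$$

(iii) We have $1-y(z)=(1+\nu z)(1+O(\eps))$. By Lemma \ref{return},
$$
\nl\Theta(z)=-(\lambda\tilde v+\nu)\,\nl\Psi(y(z))=-\frac{\nu\,(1+O(1/D))}{1+\nu z}.
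$$
Integrating, and using $\int_0^1\Theta'=1$ and $t=\log(1+\nu)$, we get
$$
\Theta'(z)=\frac{\nu\,(1+O(1/D))}{t\,(1+\nu z)}.
$$
Hence $\nl(\Theta^{-1})=-(\nl\Theta/\Theta')\circ\Theta^{-1}=t\,(1+O(1/D))$. Also $\nl\hat\Phi$ and $\hat\Phi'-1$ are $O(\lambda^\ell)=O(\eps t)$. The chain rule gives (iii).

(iv) Suppose that $\eta$ is $L$-Lipschitz. We have $\Theta'\asymp1$ and $\nl\Theta=O(1)$. By Lemma \ref{return}, $\nl\Theta$, and hence $\nl(\Theta^{-1})$, has Lipschitz constant $O(1+L\delta^2)$. That of $\nl\hat\Phi$ is at most $L\lambda^{2\ell}$. So $\tilde\eta$ has Lipschitz constant at most $C_0(1+L\delta^2)$, where $C_0$ depends only on $\ell$. Take $L=2C_0$. \qed

\medskip

We record two consequences. Suppose that each $R^{i+1}f$ is obtained from $R^if=f_{\eta_i,v_i}$ as in Lemma \ref{main}(i), with $t=t_{i+1}$ and $\lambda=\lambda_{i+1}$. Then $c_{q^i}(f)=-\lambda_1\cdots\lambda_i\,\eps v_i$. So
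\begin{equation}\label{ratio}
\rho_i(f)=\eps\,(e^{t_{i+1}}-1)(1+O(\delta)).
\end{equation}
If two such maps $f$ and $g$ are differentiably conjugate at the critical point, then $c_{q^i}(g)/c_{q^i}(f)$ has a finite non-zero limit, and so $\rho_i(g)/\rho_i(f)\to1$.

Secondly, \eqref{conj} gives $c_{iq-k}(f)=B_k(c_i(Rf))$ for $i\ge1$ and $0\le k<q$. The critical point is recurrent, so
\begin{equation}\label{cantor}
\CC(f)=\bigcup_{0\le k<q}B_k(\CC(Rf)).
\end{equation}
Iterating this equality and using Lemma \ref{branches}, we see that $\CC(f)$ is a Cantor set.

\subsection{Proof of Theorem \ref{chaos}}

Call a closed interval $J\subset[1,9]$ a {\it crossing} if the values of $s-K/D$ at its endpoints have opposite signs and absolute value greater than $1/10$.

\begin{lemma}\label{orbits}
Let $J_i$, $i\in\mathbb{Z}$, be crossings. There are $t_i\in J_i$, $v_i\in[1-\delta,1]$ and $L$-Lipschitz functions $\eta_i$ with $\|\eta_i-t_i\|_{C^0}\le1/50$ such that
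$$
Rf_{\eta_i,v_i}=f_{\eta_{i+1},v_{i+1}}
$$
for all $i$, as in Lemma \ref{main}{\rm(i)} with $t=t_{i+1}$. If the sequence $J_i$ is periodic, this orbit can be chosen with the same period. If only the indices $i\ge0$ are used, we can choose $\eta_0\equiv t_0$.
\end{lemma}

\begin{proof}
Let $X\subset C^0[0,1]$ be the set of $L$-Lipschitz functions of norm at most $1/50$. The set
$$
\prod_i\ X\times[1-\delta,1]\times J_i
$$
is convex, and compact in the product topology. Given a point $(\xi_i,v_i,t_i)_i$ of it, put $\eta_i=t_i+\xi_i$. Let $V_i$, $E_i$ and $\tilde\eta_i$ be given by Lemma \ref{main} for the data $(\eta_i,v_i,t_{i+1},v_{i+1})$. Since $t_{i+1}\in[1,9]$, Lemma \ref{main}(ii) and \eqref{Ps} give
$$
\big|E_i/D-(K/D-s(t_i))\big|\le 4/50+o(1)<1/10 .
$$
So there is a sign $e_i$, depending only on $J_i$, such that $e_iE_i>0$ whenever $t_i$ is the left endpoint of $J_i$, and $e_iE_i<0$ whenever $t_i$ is the right endpoint. Let $\pi_i:\mathbb{R}\to J_i$ be the nearest point projection, and consider the map
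$$
(\xi_i,v_i,t_i)_i\ \longmapsto\ \big(\tilde\eta_{i-1}-t_i,\ V_i,\ \pi_i(t_i+e_iE_i)\big)_i .
$$
By Lemma \ref{main}, it is a continuous map of the product into itself. By the Schauder--Tychonoff Theorem, it has a fixed point.

At this point $\eta_{i+1}=\tilde\eta_i$ and $v_i=V_i$. If $e_iE_i$ were positive, then $t_i$ would be the right endpoint of $J_i$; if it were negative, then $t_i$ would be the left endpoint. Both contradict the choice of $e_i$. Hence $E_i=0$, and Lemma \ref{main}(i) applies.

In the periodic case we restrict the map to periodic sequences. In the one-sided case we keep $\xi_0=0$ fixed.
\end{proof}

Now take $K=D$. By \eqref{table}, the intervals $J^1=[1,2]$ and $J^2=[6,7]$ are crossings.

For each sequence $\omega=(\omega_i)_{i\ge0}$ in $\{1,2\}$, Lemma \ref{orbits} gives a map $f_\omega$ of type $\sigma$, with constant nonlinearity, and with $t_i\in J^{\omega_i}$ for all $i$. This map has the form $\alpha+\beta e^{t_0p(x)}$. If $\omega_{i+1}=1$ and $\omega'_{i+1}=2$, then \eqref{ratio} gives $\rho_i(f_{\omega'})>2\rho_i(f_\omega)$. So $f_\omega$ and $f_{\omega'}$ are not differentiably conjugate at the critical point, unless $\omega_i=\omega_i'$ for all large $i$. Each class of eventually equal sequences is countable. This proves (i).

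For (ii), consider all the two-sided sequences $(\eta_i,v_i,t_i)$ as in Lemma \ref{orbits} with $t_i\in J^1\cup J^2$. They form a compact set, invariant under the shift. The corresponding maps $f_{\eta_0,v_0}$ form a compact set $\mathcal{H}$ with $R(\mathcal{H})=\mathcal{H}$. The graph of $R|\mathcal{H}$ is compact, so $R|\mathcal{H}$ is continuous.

Give a map in $\mathcal{H}$ the symbol $1$ if $\eta<4$, and the symbol $2$ if $\eta>4$. The symbols of the maps $R^if$, $i\ge0$, define a continuous semiconjugacy to the shift. By Lemma \ref{orbits} it is onto, and there is a periodic point over every periodic sequence. By \eqref{ratio}, the fixed points over the two constant sequences have different scaling ratios. \qed

\subsection{Proof of Theorem \ref{open}}

Here we start from an arbitrary map of type $\sigma$, so we must first show that Lemma \ref{main} describes its renormalization.

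\begin{lemma}\label{forward}
There is $K_0(\ell)>0$ with the following property, for $K=-K_0$ and small $\eps$. Suppose that $f=f_{\eta,v}$ has type $\sigma$, that $0\le\eta\le10$, and that $P(\eta)\ge-5$. Then $v\ge1-\delta$, and there are $t\in(0,1)$ and $\tilde v\in[0,1]$ for which $v=V$ and $E=0$. The map $Rf$ has type $\sigma$.
\end{lemma}

\begin{proof}
We have $v>0$, $c_2=f(v)$, and $c_2,\ldots,c_m>0$. By \eqref{convex},
$$
\eps v/2\le c_{m-1}^\ell\le v^{\ell^{m-1}}.
$$
Hence $1-v\le-\log v\le(T+1)/(\ell^{m-1}-1)\le\delta$.

Both $c_q$ and $c_{q+1}$ are negative. So $c_q=-\eps y_0$, where $y_0>0$ and $f(y_0)=c_{q+1}<0$. Then $y_0<\gamma(0)=O(\eps^{1/\ell})$, so $y_0\in Y$. The itinerary of $c_1$ gives $v=\Psi(y_0)$. By Lemma \ref{return}, for $0<\nu\le1$ and $\lambda=\eps\nu$,
$$
\log\frac{\eps\,(\Psi(y_0)-\Psi(-\nu))}{(1+\eps v)\,\Phi(\lambda^\ell)}
=K-P(\eta)+\log(y_0+\nu)-\ell\log\nu+O(1).
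$$
This tends to $+\infty$ as $\nu\to0$. The bound on the error does not depend on $K$, so the expression is negative at $\nu=1$ if $K_0$ is large. Choose a zero $\nu\in(0,1)$. Then $f(\lambda)=-\eps\Psi(-\nu)$, and $f^q(\lambda)=\lambda$.

We claim that $y_0\le\lambda$. Let $W$ be the set of $x\in[0,1]$ such that $f^k(x)$ has sign $\sigma_k$ for $0<k<q$. It is an interval on which $f^q$ is increasing. It contains $\lambda$, $y_0$, and every positive $c_{iq}$. If $y_0>\lambda$, then $c_{2q}=f^q(y_0)>\lambda$, and by induction $c_{iq}>\lambda$ for all $i\ge2$. This is impossible, because $\sigma_{(m+1)q}=\sigma_{m+1}$ is a minus sign.

Take $\tilde v=y_0/\lambda$ and $t=\log(1+\nu)$. By \eqref{defs}, $v=V$ and $E=0$. Finally, $c_i(Rf)=c_{iq}(f)/\lambda$ has sign $\sigma_i$.
\end{proof}

Take $K=-K_0$. In the situation of Lemma \ref{forward}, Lemma \ref{main} gives
\begin{equation}\label{law}
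t\asymp e^{-P(\eta)/(\ell-1)},\qquad \tilde\eta=t\,(1+O(1/D)).
\end{equation}
If $0\le\eta\le1/D$, then $|P(\eta)|\le5$ by \eqref{compare}. So \eqref{law} gives $\tau\le t\le1$, for some $\tau(\ell)\in(0,1)$. Let
$$
\UU_0=\{\eta:\ 0<\eta<1/D\},\qquad
\UU_1=\{\eta:\ \|\eta-t'\|_{C^0}<\tau/10\ \text{ for some } t'\in[\tau,1]\}.
$$
We have just seen that $\tilde\eta\in\UU_1$ whenever $\eta\in\{0\}\cup\UU_0$.

By concavity and \eqref{table}, $s\ge0.8\,\tau$ on $[\tau,1]$. So \eqref{Ps} gives $P(\eta)\ge\tau D/4$ for $\eta\in\UU_1$. In this case \eqref{law} gives $t\le e^{-cD}$, and $\tilde\eta\in\UU_0$. Therefore, for any map $f$ or $g$ as in the theorem, the nonlinearities of the renormalizations alternate between $\UU_0$ and $\UU_1$. The numbers $t_i$ alternate between $(0,e^{-cD}]$ and $[\tau,1]$.

By \eqref{table}, the interval $[8,9]$ is a crossing. So Lemma \ref{orbits} gives a fixed point $f_*$ of $R$, of type $\sigma$, with $t\in[8,9]$.

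(i) The sequence $\sigma$ is admissible, being the kneading sequence of $f_*$. For fixed $\eta$, the maps $f_{\eta,v}$, $0\le v\le1$, form a $C^1$ continuous family of $C^1$ unimodal maps. It goes from a map with a fixed critical point to a map with two full branches. Such a family realizes every intermediate admissible kneading sequence (see \cite[Section III.1]{CE} or \cite[Section II.4]{MS}). In particular it realizes $\sigma$.

(ii) For each $i$, one of $R^if$ and $R^ig$ has nonlinearity at most $1/D$, and the other has nonlinearity at least $\tau/2$. For the first $\Phi(\frac12)=\frac12+O(1/D)$, and for the second $\Phi(\frac12)\le\frac12-c$. Evaluating \eqref{normal} at $x=2^{-1/\ell}$, we get $\|R^if-R^ig\|_{C^0}\ge c/2$.

By \eqref{ratio}, $\rho_i(f)\asymp\eps$ for even $i$, and $\rho_i(f)=O(\eps e^{-cD})$ for odd $i$. For $g$ the parities are exchanged. So neither sequence converges, and their quotient does not tend to $1$.

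(iii) Apply \eqref{cantor} $2i$ times. By Lemma \ref{branches} and the alternation of the $t_i$, each of $\CC(f)$ and $\CC(g)$ is covered by $q^{2i}$ intervals of length at most $2e^{-cDi}$. Since $q=O(T)$, both sets have Hausdorff dimension at most
$$
\frac{2\log q}{cD}=O(T^{-2/3}\log T).
$$
On the other hand, by \eqref{cantor} the set $\CC(f_*)$ is mapped into itself by the two contractions $B_{n-1}$ and $B_{2n-1}$. So it contains their limit set. By Lemma \ref{branches}, these maps have disjoint images and derivatives at least $\delta^{\ell+2}$ in absolute value. The standard lower bound for such a limit set \cite[Proposition 9.7]{F} gives
$$
\dim_H\CC(f_*)\ge\frac{\log2}{(\ell+2)\log(1/\delta)}\ge c\,T^{-1/3}.
$$
For small $\eps$ this exceeds the upper bound above. \qed

\bigskip

The examples need a strong asymmetry, and their period grows as $\eps\to0$. They do not decide the universality conjecture for the symmetric singularity $|x|^\ell$ with arbitrary real $\ell$. They do restrict its possible proofs. The maps in Theorem \ref{chaos}(i) have a homogeneous singularity, negative Schwarzian derivative, inverse branches which are univalent in the upper half-plane, and a precompact sequence of renormalizations. So these properties together do not imply rigidity, even for stationary combinatorics. We do not know for which $\eps<1$ rigidity holds for all bounded types.

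\end{document}
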